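\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cv}{\mathrm{cv}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\title[Convoluters on semisimple Lie groups]{Convoluters and pseudomeasures on semisimple Lie groups of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A $p$-convoluter of a locally compact group $G$ is a bounded operator on $L^p(G)$ that commutes with left translations. We consider Herz's problem whether every $p$-convoluter is a $p$-pseudomeasure, for connected semisimple Lie groups with finite center. First, we show that the answer is positive if the real rank is at most $\max(p,p')$. This settles the problem, for all $p$, for $\mathrm{SL}(3,\R)$ and all other such groups of real rank two. Second, for linear groups of arbitrary rank, we show that the answer is positive for all but finitely many $p$, and for all $p$ in the case of convoluters that are bi-invariant under a maximal compact subgroup. In each case, we obtain an analogue of Kaplansky's density theorem. Earlier positive results rest on approximation properties that simple Lie groups of higher rank do not have.
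\end{abstract}

\maketitle

\section{Introduction and main results}
Let $G$ be a locally compact group, let $1<p<\infty$, and let $p'$ be the conjugate exponent. Two algebras of operators on $L^p(G)$ play the role of the group von Neumann algebra. The algebra $CV_p(G)$ of $p$-convoluters is the commutant of the left translations. Its subalgebra $PM_p(G)$ of $p$-pseudomeasures is the weak*-closed linear span of the right translations. The two coincide for $p=2$.

The question whether they coincide for $p\neq2$ goes back to Herz \cite{Her73}; see also \cite{GT19}, \cite{Whi23}. It amounts to asking whether $CV_p(G)$ is canonically the dual of the Fig\`a-Talamanca--Herz algebra $A_p(G)$, or whether $PM_p(G)$ equals its bicommutant \cite{DS19}.

Herz gave a positive answer for amenable groups. Cowling \cite{Cow98} and Daws and Spronk \cite{DS19} extended it to groups with the approximation property, and Vergara \cite{Ver17} to groups with the $p$-approximation property. These results cover the simple Lie groups of real rank one. However, simple Lie groups with finite center and real rank at least two fail the $p$-approximation property for every $p$ \cite{Ver17}. To our knowledge, Herz's problem has been open for each of these groups and each $p\neq2$, starting with $\mathrm{SL}(3,\R)$.

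In this article, we treat semisimple Lie groups of higher rank. Write $T_\varphi f=f*\varphi$. We call $T\in CV_p(G)$ \emph{approximable} if it is the weak*-limit of a net $(T_{\varphi_i})$ with $\varphi_i\in C_c(G)$ and $\|T_{\varphi_i}\|\leq\|T\|$. Approximable convoluters are pseudomeasures.

\begin{thm}\label{thm:small}
Let $G$ be a connected semisimple Lie group with finite center and real rank $r$, and suppose that $\max(p,p')\geq r$. Then every $p$-convoluter of $G$ is approximable. In particular, if $r\leq2$, then
\[
CV_p(G)=PM_p(G)\qquad\text{for all }1<p<\infty.
\]
\end{thm}

This applies to $\mathrm{SL}(3,\R)$ and $\mathrm{Sp}(2,\R)$. Hence, the equality $CV_p(G)=PM_p(G)$ does not imply the $p$-approximation property.

Our second result concerns groups of arbitrary rank. Let $K$ be a maximal compact subgroup of $G$, and let $P_K$ be the average of the right translations by $K$. We call $T$ $K$-bi-invariant if $T=P_KTP_K$. Such convoluters correspond to the $G$-invariant operators on $L^p(G/K)$.

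\begin{thm}\label{thm:general}
Let $G$ be a connected linear semisimple Lie group. There is a finite set $E(G)$ of rational numbers such that for $p\in(1,\infty)\setminus E(G)$, every $p$-convoluter of $G$ is approximable, and hence
\[
CV_p(G)=PM_p(G).
\]
Furthermore, for every $p\in(1,\infty)$, every $K$-bi-invariant $p$-convoluter is approximable.
\end{thm}

For $r\geq3$, the two theorems leave finitely many values of $p$ undecided (see Remark \ref{rem:left}).

Our starting point is the strategy of de Laat and Siebenand \cite{dLS21}, which builds on work of Samei and Wiersma \cite{SW18}. They use the Kunze-Stein phenomenon \cite{Cow78} to turn a question about closures into one about $L^{p+\eps}$-integrability, which they decide by comparing a decay rate with $2\rho/p$ in polar coordinates. We apply this strategy to kernels instead of matrix coefficients. After smoothing, the kernel of a $p$-convoluter ($p<2$) decays at the critical rate $2\rho/p$. Any additional exponential decay places it in $L^q(G)$ for some $q<p$, and the Kunze-Stein phenomenon then makes it a pseudomeasure. The problem is to remove the additional decay.

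We cut off the kernel at distance $1/\eps$ and compare the result with a cutoff along horospheres, which is contractive but not $G$-invariant. The Kunze-Stein estimate bounds the difference by $\eps$ times a Euclidean convolution norm. H\"older's inequality controls this norm in the range of Theorem \ref{thm:small}. For Theorem \ref{thm:general}, we show that the norm grows more slowly than every power of $1/\eps$.

The transference to a Euclidean space follows an idea of Ionescu \cite{Ion03}. For radial kernels on trees, a two-sided comparison with convoluters of $\Z$ was proved by Celotto, Meda and Wr\'obel \cite{CMW19}. Our comparison of constant terms with intertwining integrals is modeled on the classical argument of Harish-Chandra and Langlands (see \cite[Chapter VII]{Kna86}).

Section \ref{sec:prelim} contains preliminaries, and Section \ref{sec:smooth} deals with smooth convoluters. Theorem \ref{thm:small} is proved in Section \ref{sec:trunc}, and Theorem \ref{thm:general} in Section \ref{sec:general}.

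\section{Preliminaries}\label{sec:prelim}
From now on, $G$ is a connected semisimple Lie group with finite center and real rank $r$. Taking adjoints exchanges $p$ and $p'$ and preserves approximability. The case $p=2$ follows from Kaplansky's density theorem. We therefore assume that $1<p<2$, and we put $s=2/p-1\in(0,1)$. The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Euclidean convolution operators}
For a function $\psi$ on a Euclidean space, let $\|\psi\|_\cv$ be the norm of convolution by $\psi$ on $L^p$. If $\psi$ takes values in a Hilbert space, we put $\|\psi\|_\cv=\sup_{\|v\|=1}\|\langle\psi,v\rangle\|_\cv$. We use the following facts.
\begin{enumerate}[(E1)]
\item The norm is translation invariant, and $\|\psi\|_\cv\leq\|\psi\|_1$. Moreover, $\|\widehat\mu\,\psi\|_\cv\leq\|\mu\|\,\|\psi\|_\cv$ for every finite measure $\mu$. In particular, a fixed Schwartz function of an affine functional is a bounded multiplier, uniformly in the functional.
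\item For a real linear functional $\mu$ and $0<\theta<1$, we have
\[
\|e^{\theta\mu}\psi\|_\cv\leq\|\psi\|_\cv^{1-\theta}\|e^\mu\psi\|_\cv^\theta.
\]
\item For smooth $\psi$ on a product of two Euclidean spaces, and for some $n$ depending only on the dimension,
\[
\|\psi\|_\cv\leq\int\|\psi(Y,\cdot)\|_\cv\,dY,\qquad
\sup_Y\|\psi(Y,\cdot)\|_\cv\leq C\max_{|\mathbf n|\leq n}\|\partial^{\mathbf n}\psi\|_\cv.
\]
\end{enumerate}
Fact (E2) is the three lines theorem. For the last inequality, test $\psi$ on tensor products. This bounds the slices of the partial convolution of $\psi$ with $\phi_1*\phi_2$, for $\phi_i\in C_c$. Then apply \eqref{eq:parametrix} below twice.

\begin{lem}\label{lem:mult}
Let $J\geq1$, and let $\psi\in L^1(\R^r)$ be supported in $O_J=[-J,\infty)^r$. Let $\Phi$ be a $C^{2r}$-function on $O_J$ such that $|\Phi|\leq C_0$ and
\begin{equation}\label{eq:symbol}
|\partial^{\mathbf n}\Phi(z)|\leq C_0\min(1,e^{C_0J-z_i})\qquad\text{whenever } n_i>0,\ |\mathbf n|\leq2r.
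\end{equation}
Then $\|\Phi\psi\|_\cv\leq CJ^{2r}\|\psi\|_\cv$, where $C$ depends only on $C_0$ and $r$.
\end{lem}
\begin{proof}
Translate $O_J$ to $[0,\infty)^r$. In one variable, we have $\Phi(z)=\Phi(\infty)+\int_0^\infty(t-z)_+\Phi''(t)\,dt$. Applying this in each variable gives
\[
\Phi(z)=\sum_{I\subset\{1,\ldots,r\}}\int_{[0,\infty)^I}\Phi_I(t)\prod_{i\in I}(t_i-|z_i|)_+\,dt.
\]
Here $\Phi_I$ is the limit of $(\prod_{i\in I}\partial_i^2)\Phi$ as the remaining variables tend to infinity. By \eqref{eq:symbol}, the limits exist, and $|\Phi_I(t)|\leq C_0\min(1,e^{CJ-t_i})$ for $i\in I$. The function $z\mapsto(t-|z|)_+$ is the Fourier transform of a positive measure of mass $t$. The assertion follows from (E1).
\end{proof}

\subsection{Structure theory}
Fix an Iwasawa decomposition $G=KAN$, and write $g=k(g)e^{H(g)}n(g)$, with $H(g)\in\fa$. Let $\Delta$ be the set of simple restricted roots, and let $\rho$ be half the sum of the positive roots, with multiplicities. Put
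\[
\rho_p=2\rho/p=(1+s)\rho.
\]
The Cartan projection $\kappa(g)\in\overline{\fa^+}$ is defined by $g\in Ke^{\kappa(g)}K$. In polar coordinates, the density of Haar measure is at most $Ce^{2\rho(Z)}$. It is at least $ce^{2\rho(Z)}$ if $\alpha(Z)\geq1$ for all $\alpha\in\Delta$. The length $|g|=\log\|\mathrm{Ad}(g)\|$ is comparable with $|\kappa(g)|$, and $|H(g)|\leq C|g|$.

For $\Theta\subset\Delta$, let $Q=MA_QU$ be the Langlands decomposition of the standard parabolic subgroup with $\fa_Q=\bigcap_{\alpha\in\Theta}\ker\alpha$. We have an orthogonal decomposition $\fa=\fa_M\oplus\fa_Q$, and accordingly $\rho=\rho_M+\rho_Q$. Let $K_M=K\cap M$, and let $\bar U\subset\bar N$ be the groups opposite to $U\subset N$.

If $\mu-\rho$ is strictly dominant, then for some $c>0$,
\begin{equation}\label{eq:GK}
\int_{\bar U}e^{-\mu(H(\bar u))+c|\bar u|}\,d\bar u<\infty.
\end{equation}
This follows from the convergence of the Gindikin-Karpelevich integral and the inequality $|\bar n|\leq C(1+\rho(H(\bar n)))$ on $\bar N$ (see \cite[Chapter 4]{GV88}). The case $\mu=\rho_p$, which requires $p<2$, is the form in which we use the Kunze-Stein phenomenon.

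\subsection{A smooth Cartan projection}
For $\alpha\in\Delta$, let $v_\alpha$ be a unit vector spanning the top exterior power of the Lie algebra of $U$, for $\Theta=\Delta\setminus\{\alpha\}$. It generates an irreducible subrepresentation $\pi_\alpha$ of an exterior power of $\mathrm{Ad}$. Its weight $\omega_\alpha$ is a positive multiple of the fundamental weight associated with $\alpha$. In all finite-dimensional representations, we use inner products for which $K$ is unitary and $A$ is self-adjoint. Then
\[
\|\pi_\alpha(g)v_\alpha\|=e^{\omega_\alpha(H(g))},\qquad\|\pi_\alpha(g)\|=e^{\omega_\alpha(\kappa(g))}.
\]
Define smooth maps $\ell,j\colon G\to\fa$ by
\[
e^{\omega_\alpha(\ell(g))}=\|\pi_\alpha(g)\|_{\mathrm{HS}},\qquad j(g)=\ell(g)-H(g).
\]
The map $\ell$ is $K$-bi-invariant, and $\ell-\kappa$ is bounded. Both $j(G)$ and $H(\bar N)$ lie in the cone $\fc=\{v\in\fa\mid\omega_\alpha(v)\geq0\text{ for all }\alpha\}$. A strictly dominant functional is at least $c|v|$ on $\fc$. For $x\in G$ and $Z\in\fa$, we have
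\begin{equation}\label{eq:ell}
\ell(xe^Z)=Z+H(x)+j(xe^Z).
\end{equation}

\subsection{A reproducing formula}
We write $R_g$ for right translation and $R_D$, with $D\in U(\mathfrak g)$, for the corresponding derivatives. For every $n$, there are finitely many $D_l\in U(\mathfrak g)$ and $\phi_l\in C_c^n(G)$ such that
\begin{equation}\label{eq:parametrix}
\varphi(g)=\sum_l\int_G(R_{D_l}\varphi)(gy)\,\phi_l(y)\,dy\qquad\text{for all }\varphi\in C^\infty(G).
\end{equation}
This holds on every Lie group: cut off a local fundamental solution of a high power of a Laplacian. The same formula is available on the left.

\section{Smooth convoluters}\label{sec:smooth}
\begin{dfn}
Let $\cC$ be the space of all $\varphi\in C^\infty(G)$ such that $\|\varphi'\|_p+\|T_{\varphi'}\|<\infty$ for every two-sided derivative $\varphi'$ of $\varphi$, equipped with these seminorms.
\end{dfn}

For a quantity $a$ depending on $\varphi$, we write $a\lesssim b$ if $a\leq\mathbf q(\varphi)\,b$ for a continuous seminorm $\mathbf q$ that is independent of the other variables. Derivatives act continuously on $\cC$, and each of the defining seminorms of $R_g\varphi$ is $\lesssim e^{C|g|}$.

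\begin{lem}\label{lem:reduction}
If $T_\varphi$ is approximable for all left $K$-finite $\varphi\in\cC$, then every $p$-convoluter is approximable. If this holds for all left $K$-invariant $\varphi\in\cC$, then every $K$-bi-invariant $p$-convoluter is approximable.
\end{lem}
\begin{proof}
Let $T\in CV_p(G)$ and $\phi_1,\phi_2\in C_c^\infty(G)$. Then $T_{\phi_2}TT_{\phi_1}=T_\varphi$, where $\varphi=(T\phi_1)*\phi_2$. Left derivatives of $\varphi$ fall on $\phi_1$, and right derivatives on $\phi_2$. Hence $\varphi\in\cC$, and $\varphi$ is left $K$-finite if $\phi_1$ is.

Left $K$-finite test functions are dense in $L^1(G)$, so they contain an approximate identity of norm one. Along it, $T_\varphi\to T$ and $T_\varphi P_K\to TP_K$ in the weak*-topology, and all these operators have norm at most $\|T\|$. The kernel of $T_\varphi P_K$ is a left $K$-invariant element of $\cC$.
\end{proof}

The next lemma identifies the critical rate of decay.

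\begin{lem}\label{lem:decay}
For $\varphi\in\cC$ and $Z\in\fa$, let
\[
\Psi(Z)=\sup\{e^{\rho_p(\ell(g))}|\varphi(g)| : g\in G,\ |\ell(g)-Z|\leq1\},
\]
where $\sup\emptyset=0$. Then $\|\Psi\|_{L^p(\fa)}\lesssim1$. In particular,
\begin{equation}\label{eq:decay}
|\varphi(g)|\lesssim e^{-\rho_p(\ell(g))}\leq e^{-\rho_p(H(g))}.
\end{equation}
\end{lem}
\begin{proof}
Choose $Z_0\in\fa$ and a compact set $B=KBK$ such that $|\ell(g)-Z|\leq1$ implies $g\in Be^{Z+Z_0}B$ and $\alpha(Z+Z_0)\geq1$ for all $\alpha\in\Delta$. The function $\varphi^*(g)=\sup_{BgB}|\varphi|$ is $K$-bi-invariant. Applying \eqref{eq:parametrix} on both sides gives $\|\varphi^*\|_p\lesssim1$. Since $\Psi(Z)^p\leq Ce^{2\rho(Z)}\varphi^*(e^{Z+Z_0})^p$, integration in polar coordinates gives the first assertion. The second one follows because $\Psi\geq e^{\rho_p(\ell(g))}|\varphi(g)|$ on a ball of radius one.
\end{proof}

We will also need a transference result for constant terms.

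\begin{lem}\label{lem:constant}
Let $Q=MA_QU$ be a standard parabolic subgroup. As a function of $W\in\fa_Q$,
\[
\Big\|e^{\rho_p(W)}\int_{\bar U}\varphi(\bar ue^W)\,d\bar u\Big\|_\cv\lesssim1.
\]
\end{lem}
\begin{proof}
Equip $S=\bar UA_Q$ with the left Haar measure $db=e^{2\rho(W)}d\bar u\,dW$, where $b=\bar ue^W$. For $\phi\in C_c(G)$, put $\iota_\phi f(g)=\int_Sf(b)\phi(b^{-1}g)\,db$. This map is bounded from $L^q(S)$ to $L^q(G)$ for $q=1,\infty$, and hence for all $q$. By \eqref{eq:parametrix}, we can write
\[
\varphi(g)=\sum_l\iint\varphi_l(x^{-1}gy)\phi_l(x)\phi_l'(y)\,dx\,dy,
\]
where the $\varphi_l$ are two-sided derivatives of $\varphi$. Therefore, for bounded $f,f'$ with compact support in $S$,
\[
\Big|\iint f(b')\varphi(b'^{-1}b)f'(b)\,db'\,db\Big|
=\Big|\sum_l\int_G(T_{\varphi_l}\iota_{\phi_l}f)\,\iota_{\phi_l'}f'\Big|\lesssim\|f\|_p\|f'\|_{p'}.
\]
Let $\xi,\xi'\in C_c(\fa_Q)$, and let $B\subset\bar U$ be a compact set of measure $|B|>0$. Take $f(\bar ue^W)=|B|^{-1/p}1_B(\bar u)e^{-2\rho(W)/p}\xi(W)$, and define $f'$ in the same way from $p'$ and $\xi'$. Then $\|f\|_p=\|\xi\|_p$ and $\|f'\|_{p'}=\|\xi'\|_{p'}$, and the double integral equals
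\[
\iiint\xi(W')\xi'(W'+W)e^{\rho_p(W)}\varphi(\bar ue^W)\frac{|B\cap Be^{W'}\bar u^{-1}e^{-W'}|}{|B|}\,d\bar u\,dW\,dW'.
\]
Let $B$ run through a right F{\o}lner sequence of $\bar U$. Dominated convergence applies by \eqref{eq:decay} and \eqref{eq:GK}.
\end{proof}

\section{Truncation of convoluters}\label{sec:trunc}
Fix a smooth positive definite function $F$ on $\R$, supported in $[-1,1]$, with $F(0)=1$. For $\varphi\in\cC$, $\eps>0$, $k,k'\in K$ and $\bar n\in\bar N$, define a function of $Z\in\fa$ by
\[
d_{\eps,\bar n}(Z)=e^{\rho_p(Z)}\varphi(k'^{-1}\bar ne^Zk)\Big(F\big(\eps\rho(\ell(\bar ne^Z))\big)-F\big(\eps\rho(Z)\big)\Big).
\]

\begin{prp}\label{prp:trunc}
The operator $T_\varphi$ is approximable if
\begin{equation}\label{eq:criterion}
\lim_{\eps\to0}\ \sup_{k,k'\in K}\int_{\bar N}\|d_{\eps,\bar n}\|_\cv\,d\bar n=0.
\end{equation}
\end{prp}
\begin{proof}
The function $\varphi_\eps=\varphi\cdot F(\eps\rho\circ\ell)$ has compact support. Use the coordinates $g=bk$, with $b=\bar n_1e^{Z_1}\in\bar NA$ and $k\in K$. Haar measure is then $e^{2\rho(Z_1)}d\bar n_1\,dZ_1\,dk$. Let $U_t$ be multiplication by $e^{it\eps\rho(Z_1)}$. Write $F(u)=\int e^{itu}\,d\mu(t)$ with a probability measure $\mu$. The operator
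\[
S_\eps=\int U_tT_\varphi U_t^{-1}\,d\mu(t)
\]
has norm at most $\|T_\varphi\|$. For $f\in C_c(G)$, substitute $y=b(\bar ne^Z)^{-1}k'$ in the integral $\int f(y)\varphi(y^{-1}bk)\,dy$. Then $dy=d\bar n\,dZ\,dk'$, and we find
\[
(T_{\varphi_\eps}-S_\eps)f(bk)=\int_K\int_{\bar N}\int_\fa d_{\eps,\bar n}(Z)\,e^{-\rho_p(Z)}f(be^{-Z}\bar n^{-1}k')\,dZ\,d\bar n\,dk'.
\]
Right translation by $\bar n^{-1}$ is an isometry of $L^p(\bar NA)$. Multiplication by $e^{\rho_p(Z_1)}$ identifies this space with $L^p(\bar N\times\fa)$, and it turns the inner integral into convolution by $d_{\eps,\bar n}$ in the variable $Z_1$. By Minkowski's inequality and \eqref{eq:criterion}, we obtain $\|T_{\varphi_\eps}-S_\eps\|\to0$.

Hence $\limsup\|T_{\varphi_\eps}\|\leq\|T_\varphi\|$. Since $\varphi_\eps\to\varphi$ locally uniformly, $T_{\varphi_\eps}\to T_\varphi$ in the weak*-topology. Rescaling by factors tending to one completes the proof.
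\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
By Lemma \ref{lem:reduction}, it suffices to verify \eqref{eq:criterion} for $\varphi\in\cC$. We may assume that $r\geq1$. The function $\Psi$ from Lemma \ref{lem:decay} lies in $L^p(\fa)$ and is supported within bounded distance of $\fa^+$. By H\"older's inequality, applied outside a large ball,
\[
I(R):=\int_{\rho(Z)\leq R}\Psi(Z)\,dZ=o(R^{r/p'})\qquad(R\to\infty).
\]
Since $r\leq p'$, we have $I(R)=o(R)$.

Put $u=H(\bar n)+j(\bar ne^Z)\in\fc$. By \eqref{eq:ell}, the difference of the two values of $F$ in $d_{\eps,\bar n}(Z)$ is at most $C\eps\rho(u)$ in absolute value, and it vanishes if $\rho(Z)>1/\eps$. Moreover,
\[
e^{\rho_p(Z)}|\varphi(k'^{-1}\bar ne^Zk)|\leq Ce^{-\rho_p(u)}\int_{|v-j(\bar ne^Z)|\leq1}\Psi(Z+H(\bar n)+v)\,dv.
\]
Integrating over $Z$, and writing $L=1+|\bar n|+|v|$, we get
\[
\|d_{\eps,\bar n}\|_1\leq C\int_{\mathrm{dist}(v,\fc)\leq1}e^{-\rho_p(H(\bar n)+v)}\,L\,\eps\,I(\eps^{-1}+CL)\,dv.
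\]
The factor $\eps I(\eps^{-1}+CL)$ tends to zero and is at most $CL$ for $\eps\leq1$. Now \eqref{eq:criterion} follows from \eqref{eq:GK} and dominated convergence.
\end{proof}

\section{Linear semisimple Lie groups of arbitrary rank}\label{sec:general}
In this section, $G$ is linear. Fix a finite-dimensional unitary representation $(\tau,V)$ of $K$. Let $\cC_\tau$ be the space of functions $\varphi\colon G\to V$ with coordinates in $\cC$ such that $\varphi(kg)=\tau(k)\varphi(g)$ for $k\in K$. It is stable under right translations and right derivatives. Every left $K$-finite element of $\cC$ is a coordinate of such a function, for a suitable $\tau$.

From now on, $\varphi$ ranges over $\cC_\tau$, and all estimates are asserted for sufficiently small $\eps>0$. For $\lambda\in\fa^*$, we write $\lambda_\eps=\lambda-\eps\rho$. Let
\[
\cD=\Big\{\rho_p-\sum_{\alpha\in\Delta}c_\alpha\alpha : c_\alpha\geq0\Big\}.
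\]
Fix $\eta_0\in C^\infty(\R)$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$, and put $\eta(Z)=\prod_{\alpha\in\Delta}\eta_0(\alpha(Z))$.

\begin{dfn}
For $\lambda\in\cD$, let $\gamma(\lambda)$ be the infimum of all $t\geq0$ such that, as a function of $Z\in\fa$,
\[
\|\eta(Z)e^{\lambda_\eps(Z)}\varphi(e^Z)\|_\cv\lesssim\eps^{-t}.
\]
\end{dfn}

\begin{lem}\label{lem:gamma}
The function $\gamma$ is convex, is at most $r$, and vanishes in the interior of $\cD$. Moreover, $\gamma(\lambda-c\alpha)\leq\gamma(\lambda)$ for $\alpha\in\Delta$ and $c>0$.
\end{lem}
\begin{proof}
Convexity follows from (E2). The next two assertions follow by estimating the $L^1$-norm with \eqref{eq:decay}. On the support of $\eta$, we have $e^{-c\alpha}=e^ce^{-c|\alpha+1|}$, which is the Fourier transform of a finite measure. This gives the last assertion.
\end{proof}

We first show that $\gamma$ controls $\varphi$ on all cosets $xA$. This requires a smooth substitute for polar coordinates.

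By Chevalley's theorem, the unipotent group $N$ is the stabilizer of a vector in a finite-dimensional representation of $G$. Decomposing this vector, we obtain a finite family of irreducible representations $\pi$ with $N$-fixed unit vectors $v_\pi$, such that no element of $K\setminus\{e\}$ fixes all $v_\pi$. We add the pairs $(\pi_\alpha,v_\alpha)$ to this family. Each $v_\pi$ has the highest restricted weight $\omega_\pi$ of $\pi$. Let $\mathbb S$ be the product of the Hilbert-Schmidt unit spheres of these representations, and put
\[
[g]=\big(\pi(g)/\|\pi(g)\|_{\mathrm{HS}}\big)_\pi\in\mathbb S.
\]
We identify $\fa$ with $\R^r$ through the coordinates $z_\alpha=\alpha(Z)$, $\alpha\in\Delta$.

\begin{lem}\label{lem:sections}
\mbox{}
\begin{enumerate}[(i)]
\item There are finitely many $\chi_i\in C^\infty(\mathbb S)$, and smooth maps $k_i$ and $y_i$ from a neighborhood of $\operatorname{supp}\chi_i$ to $K$ and $G$, respectively, such that $\sum_i\chi_i([g])=1$ for all $g\in G$ and
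\[
g=k_i([g])\,e^{\ell(g)}\,y_i([g])\qquad\text{if }[g]\in\operatorname{supp}\chi_i.
\]
\item There is a constant $C_0$ such that for $J\geq1$ and $|x|\leq J$, the maps $Z\mapsto[xe^Z]$ and $Z\mapsto j(xe^Z)$ satisfy \eqref{eq:symbol} on $O_J$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The map $k\mapsto(\pi(k)v_\pi)_\pi$ embeds $K$ as a closed submanifold. The map $n\mapsto(\pi(n)^*v_\pi)_\pi$ does the same for $N$, because its image is a free orbit of the unipotent group $\bar N$. We have
\[
\pi(k(g))v_\pi=\frac{\pi(g)v_\pi}{\|\pi(g)v_\pi\|},\qquad
\pi(n(g))^*v_\pi=\frac{\pi(g)^*\pi(g)v_\pi}{\|\pi(g)v_\pi\|^2},
\]
and $\omega_\alpha(j(g))=-\log\|[g]_{\pi_\alpha}v_\alpha\|$.

Let $\xi$ lie in the closure of $[G]$. By the polar decomposition and compactness, there is a $k_0\in K$ with $\xi_\pi\pi(k_0)v_\pi\neq0$ for all $\pi$. Apply the formulas above to $gk_0$, and compose with retractions of tubular neighborhoods onto the two submanifolds. This expresses $k(gk_0)$, $n(gk_0)$ and $j(gk_0)$ as smooth functions of $[g]$ on a neighborhood of $\xi$. Since
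\[
g=k(gk_0)\,e^{\ell(g)}\,e^{-j(gk_0)}n(gk_0)k_0^{-1},
\]
a partition of unity gives the assertion.

(ii) Let $P_\mu$ denote the projection onto the weight space of weight $\omega_\pi-\mu$, where $\mu$ is a non-negative integral combination of $\Delta$. Put
\[
E_\pi(Z)=e^{-\omega_\pi(Z)}\pi(xe^Z)=\sum_\mu e^{-\mu(Z)}\pi(x)P_\mu.
\]
All norms in the rest of the proof are Hilbert-Schmidt norms. The summands are orthogonal, so $\|\partial^{\mathbf n}E_\pi\|\leq C\|E_\pi\|$. If $n_\alpha>0$, only those $\mu$ that involve $\alpha$ contribute. On $O_J$, we then have $\|\partial^{\mathbf n}E_\pi\|\leq Ce^{CJ-z_\alpha}$, whereas $\|E_\pi\|\geq e^{-CJ}$. The assertion follows from the chain rule, because $[xe^Z]_\pi=E_\pi/\|E_\pi\|$ and $\omega_\alpha(j(xe^Z))=\log\|E_{\pi_\alpha}\|-\omega_\alpha(H(x))$.
\end{proof}

\begin{prp}\label{prp:cosets}
Let $\lambda\in\cD$ be strictly dominant, and let $t>\gamma(\lambda)$. Let $w\in C^\infty(\fa)$ satisfy $|\partial^{\mathbf n}w(v)|\leq1+|v|$ for $v\in\fc$ and $|\mathbf n|\leq2r$. Then, uniformly in $w$ and $x\in G$,
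\[
\big\|e^{\lambda_\eps(Z)}\varphi(xe^Z)\,w(j(xe^Z))\big\|_\cv\lesssim\eps^{-t}e^{-\lambda_\eps(H(x))}(1+|x|)^{2r}.
\]
\end{prp}
\begin{proof}
Choose $h\in C_c^\infty(\fa)$ with $\int h=1$ and $\ell(G)+\operatorname{supp}h\subset\fa^+$. Write $g=xe^Z$ and $j=j(g)$, and evaluate $\chi_i$, $k_i$ and $y_i$ at $[g]$. By Lemma \ref{lem:sections}, $\varphi(g)=\sum_i\chi_i\tau(k_i)\varphi(e^{\ell(g)}y_i)$. For $v\in\fa$, put
\[
Z_v=Z+H(x)+v=\ell(g)+v-j.
\]
Apply \eqref{eq:parametrix} with $n=2r$ to $\varphi(e^{\ell(g)}y_i)$, and average over $v$ against $h(v-j)$. The function in the statement then equals
\[
\sum_l\int_\fa\int_Ge^{-\lambda_\eps(H(x)+v)}\,\Phi_{l,v,y}(Z)\,\psi_{l,y}(Z_v)\,dy\,dv,
\]
where
\begin{align*}
\psi_{l,y}(Z)&=\eta(Z)e^{\lambda_\eps(Z)}(R_yR_{D_l}\varphi)(e^Z),\\
\Phi_{l,v,y}(Z)&=w(j)\,h(v-j)\sum_i\chi_i\,\phi_l(y_i^{-1}e^{v-j}y)\,\tau(k_i).
\end{align*}
Here we used that $\eta(Z_v)=1$ whenever $h(v-j)\neq0$.

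The function $\Phi_{l,v,y}$ vanishes unless $y$ lies in a fixed compact set and $v$ lies within bounded distance of $\fc$. For such $y$, we have $\|\psi_{l,y}\|_\cv\lesssim\eps^{-t}$. The function $Z\mapsto\psi_{l,y}(Z_v)$ is supported in $O_J$, with $J=C(1+|x|+|v|)$. By Lemma \ref{lem:sections} and the chain rule, the entries of $(1+|v|)^{-1}\Phi_{l,v,y}$ satisfy the hypotheses of Lemma \ref{lem:mult}. Hence, the norm in question is
\[
\lesssim\eps^{-t}e^{-\lambda_\eps(H(x))}\int_{\mathrm{dist}(v,\fc)\leq C}e^{-\lambda_\eps(v)}(1+|v|)(1+|x|+|v|)^{2r}\,dv.
\]
Since $\lambda$ is strictly dominant, the integral is at most $C(1+|x|)^{2r}$.
\end{proof}

Next, we recall the standard intertwining operators. Let $Q=MA_QU$ be a proper standard parabolic subgroup. For $\bar u\in\bar U$, write
\[
\bar u\in x_{\bar u}U,\qquad x_{\bar u}=k_Q(\bar u)m_Q(\bar u)e^{H_Q(\bar u)}\in KMA_Q.
\]
Then $H(x_{\bar u})=H(\bar u)$. Also $|x_{\bar u}|\leq|\bar u|$, because the Levi component of an element of $Q$ is its block diagonal part in the adjoint representation. For a unitary representation $\sigma$ of $M$ and $\zeta\in\fa_{Q,\mathbb C}^*$, consider the operator
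\[
A(\sigma,\zeta)=\int_{\bar U}e^{-(\zeta+\rho_Q)(H_Q(\bar u))}\,\tau(k_Q(\bar u))\otimes\sigma(m_Q(\bar u))^{-1}\,d\bar u
\]
on $\cK_\sigma=(V\otimes\mathcal H_\sigma)^{K_M}$, where the integral is paired with vectors in $\cK_\sigma$. Let $M_0$ be the centralizer of $A$ in $K$. We use the following facts (see \cite[Chapters VII and XIV]{Kna86} and \cite{KS80}).
\begin{enumerate}[({A}1)]
\item For tempered $\sigma$, the integral converges and is holomorphic in $\zeta$ if $\langle\operatorname{Re}\zeta,\beta\rangle>0$ for all roots $\beta$ of $U$. By the bound on tempered matrix coefficients in \cite{CHH88}, its norm is bounded uniformly in $\sigma$ and locally uniformly in $\operatorname{Re}\zeta$.
\item Suppose that $\sigma$ embeds infinitesimally into the principal series of $M$ with parameters $\sigma_0\in\widehat{M_0}$ and $\xi\in\fa_{M,\mathbb C}^*$. Consider the product, over the indivisible roots $\beta$ of $U$, of the meromorphically continued rank one operators
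\[
A_\beta(\sigma_0,z_\beta),\qquad z_\beta=\langle\xi+\zeta,\beta\rangle/\langle\beta,\beta\rangle,
\]
on $(V\otimes\mathcal H_{\sigma_0})^{M_0}$, in a suitable order. Where the factors are holomorphic, $A(\sigma,\zeta)$ is similar to the restriction of this product to an invariant subspace.
\item There is an integer $d\geq1$, depending only on $G$, such that the functions $A_\beta(\sigma_0,z)^{\pm1}$ are holomorphic outside $\frac1d\Z$. They are polynomially bounded on closed vertical strips that avoid $\frac1d\Z$.
\end{enumerate}
For (A3), recall that the entries of $A_\beta$ are combinations of quotients of Gamma functions \cite{Wal75}. Its inverse is the opposite intertwining operator times the rank one Plancherel density, which is a polynomial, possibly multiplied by a tangent or cotangent.

Let $\Omega$ denote the Casimir element of $M$. We call the pair $(p,\tau)$ \emph{regular} if for every proper standard $Q$, there are constants $C,n$ such that
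\begin{equation}\label{eq:regular}
\|A(\sigma,\zeta)^{-1}\|\leq C(1+|\zeta|+|\sigma(\Omega)|)^n
\end{equation}
for all irreducible tempered $\sigma$ and all $\zeta$ whose real part lies in a fixed neighborhood of $s\rho_Q$.

\begin{lem}\label{lem:regular}
Outside a finite set of rational values of $p\in(1,2)$, the pair $(p,\tau)$ is regular for every $\tau$. If $\tau$ is trivial, it is regular for every $p\in(1,2)$.
\end{lem}
\begin{proof}
Let $\sigma$ be irreducible and tempered, with $\cK_\sigma\neq0$. Then $\sigma$ is contained in a representation induced from a discrete series representation $\delta$ and a unitary character $e^{i\nu}$. Only finitely many discrete series representations contain a given type of a maximal compact subgroup. By Frobenius reciprocity, $\delta$ therefore belongs to a finite set depending on $\tau$.

Embed each such $\delta$ into a principal series, with parameters $(\sigma_0,\xi_0)$, by Casselman's subrepresentation theorem. Then (A2) applies with $\xi=\xi_0+i\nu$, and $\sigma(\Omega)=-|\nu|^2+O(1)$. The infinitesimal character of $\delta$ is integral, so a fixed multiple of $\xi_0$ lies in the restricted root lattice. After enlarging $d$, independently of $\tau$, we have $\langle\xi_0,\beta\rangle/\langle\beta,\beta\rangle\in\frac1d\Z$ for all $\beta$.

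For a root $\beta$ of $U$, the number $a_\beta=\langle\rho_Q,\beta\rangle/\langle\beta,\beta\rangle$ is positive and rational. Exclude the finitely many $s\in(0,1)$ for which $sa_\beta\in\frac1d\Z$ for some $Q$ and $\beta$. If $\operatorname{Re}\zeta$ is close to $s\rho_Q$, all $z_\beta$ then lie in finitely many strips as in (A3). By (A2), the reciprocals of the eigenvalues of $A(\sigma,\zeta)$ are polynomially bounded in $|\zeta|+|\nu|$, and $\dim\cK_\sigma$ is bounded. The norm of $A(\sigma,\zeta)$ is bounded by (A1), so Cramer's rule gives \eqref{eq:regular}.

If $\tau$ is trivial, then $\sigma$ is spherical, and we can take $\sigma_0$ trivial and $\xi_0=0$. Hence $\operatorname{Re}z_\beta$ is close to $sa_\beta>0$. The operators $A_\beta$ are the Gindikin-Karpelevich factors, whose reciprocals are holomorphic and polynomially bounded on closed strips in the open right half-plane. So no value of $s$ has to be excluded.
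\end{proof}

The following proposition is the main step.

\begin{prp}\label{prp:zero}
If $(p,\tau)$ is regular, then $\gamma(\rho_p)=0$.
\end{prp}
\begin{proof}
Suppose that $\gamma_0=\gamma(\rho_p)>0$. By Lemma \ref{lem:gamma}, this is the maximum of $\gamma$. For $\Theta\subset\Delta$, let $\cD_\Theta$ be the relatively open face of $\cD$ on which $c_\alpha>0$ exactly for $\alpha\in\Theta$. By convexity, either $\gamma=\gamma_0$ on all of $\cD_\Theta$, or $\gamma<\gamma_0$ on all of $\cD_\Theta$. Choose a maximal $\Theta$ of the first kind. Then $\Theta\neq\Delta$. Let $Q=MA_QU$ be the corresponding parabolic subgroup. We will find a point of $\cD_\Theta$ at which $\gamma<\gamma_0$.

Put $\lambda=\rho_p-\frac s2\rho_M\in\cD_\Theta$. Then $\lambda-\rho=\frac s2(\rho+\rho_Q)$ is strictly dominant. Fix $a\in(0,1)$ so small that $\lambda-a\beta$ is strictly dominant whenever $\beta$ is a root of $U$ or the sum of a non-empty subset of $\Delta\setminus\Theta$. These points belong to faces $\cD_{\Theta'}$ with $\Theta'\supsetneq\Theta$. Hence, there is a $t_1$ such that
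\[
\gamma(\lambda-a\beta)<t_1<\gamma_0\qquad\text{for all such }\beta.
\]
For $m\in M$ and $W\in\fa_Q$, define
\begin{gather*}
f_\eps(m,W)=e^{\lambda_\eps(W)}\varphi(me^W),\\
\Gamma_\eps(m,W)=e^{\lambda_\eps(W)}\int_{\bar U}\varphi(\bar ume^W)\,d\bar u,\\
I_\eps(m,W)=e^{\lambda_\eps(W)}\int_{\bar U}\varphi(x_{\bar u}me^W)\,d\bar u.
\end{gather*}
Note that $\lambda_\eps=(1+s-\eps)\rho_Q$ on $\fa_Q$.

\medskip
\emph{Step 1. There is a $t\in(t_1,\gamma_0)$ such that}
\begin{equation}\label{eq:step1}
\Big(\int_M\|I_\eps(m,\cdot)\|_\cv^2\,dm\Big)^{1/2}\lesssim\eps^{-t}.
\end{equation}
Let $t_0>\gamma_0$. By Proposition \ref{prp:cosets}, for $x=\bar u$ and for $x=x_{\bar u}$,
\begin{equation}\label{eq:size}
\|e^{\lambda_\eps(Z)}\varphi(xe^Z)\|_\cv\lesssim\eps^{-t_0}e^{-\lambda_\eps(H(\bar u))}(1+|\bar u|)^{2r}.
\end{equation}
We claim that also
\begin{equation}\label{eq:difference}
\big\|e^{\lambda_\eps(Z)}\big(\varphi(\bar ue^Z)-\varphi(x_{\bar u}e^Z)\big)\big\|_\cv\lesssim\eps^{-t_1}e^{C|\bar u|}.
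\end{equation}
Write $x_{\bar u}^{-1}\bar u$ as a product, over the roots $\beta$ of $U$, of elements $e^X$ with $X\in\mathfrak g_\beta$ and $|X|\leq Ce^{C|\bar u|}$. By telescoping, it suffices to consider $D(Z)=\varphi(xe^Xe^Z)-\varphi(xe^Z)$, where $|x|\leq C(1+|\bar u|)$. Since $e^{uX}e^Z=e^Z\exp(ue^{-\beta(Z)}X)$, we have
\[
(1+e^{\beta(Z)})D(Z)=\varphi(xe^Xe^Z)-\varphi(xe^Z)+\int_0^1(R_X\varphi)(xe^{uX}e^Z)\,du.
\]
Apply Proposition \ref{prp:cosets} with the weight $\lambda-a\beta$ to each term on the right. The function $e^{a\beta}/(1+e^\beta)$ is a bounded multiplier by (E1), so \eqref{eq:difference} follows.

Derivatives in $Z$ of the functions in \eqref{eq:size} and \eqref{eq:difference} are functions of the same form, with $\varphi$ replaced by right derivatives. By (E3), both estimates therefore hold on each slice $Y+\fa_Q$, uniformly in $Y\in\fa_M$.

Take the geometric mean of the two resulting bounds for the difference, with exponents $\theta$ and $1-\theta$. If $\theta<1$ is close to one, this mean is integrable over $\bar U$ by \eqref{eq:GK}. With $t=\theta t_0+(1-\theta)t_1$, we get
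\[
\|\Gamma_\eps(e^Y,\cdot)-I_\eps(e^Y,\cdot)\|_\cv\lesssim\eps^{-t}e^{-\lambda_\eps(Y)}.
\]
Integrating \eqref{eq:size} gives $\|\Gamma_{\eps/\theta}(e^Y,\cdot)\|_\cv\lesssim\eps^{-t_0}e^{-\lambda_{\eps/\theta}(Y)}$. Lemma \ref{lem:constant}, applied to $R_{e^Y}\varphi$, gives $\|\Gamma_0(e^Y,\cdot)\|_\cv\lesssim e^{C|Y|}$. By (E2),
\[
\|\Gamma_\eps(e^Y,\cdot)\|_\cv\lesssim\eps^{-\theta t_0}e^{C(1-\theta)|Y|-\theta\lambda(Y)+\eps\rho(Y)}.
\]
On the positive chamber of $\fa_M$, we have $\lambda(Y)=(1+\frac s2)\rho_M(Y)$ and $\rho_M(Y)\geq c|Y|$. For $\theta$ close to one, it follows that on this chamber,
\[
\|I_\eps(e^Y,\cdot)\|_\cv\lesssim\eps^{-t}e^{-(1+s/4)\rho_M(Y)}.
\]
The conditions on $\theta$ do not involve $t_0$, so we can now choose $t_0$ such that $t<\gamma_0$. The function $I_\eps$ transforms by $\tau$ under left translation by $K_M$, and right translation by $K_M$ can be absorbed into $\varphi$. Integration in polar coordinates on $M$ gives \eqref{eq:step1}.

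\medskip
\emph{Step 2. We have}
\begin{equation}\label{eq:step2}
\sup_{m\in M}\|f_\eps(m,\cdot)\|_\cv\lesssim\eps^{-t}.
\end{equation}
Let $\mathrm{reg}$ be the left regular representation of $M$. Then $\cK=\cK_{\mathrm{reg}}$ consists of the functions in $L^2(M;V)$ that transform by $\tau$ under left translation by $K_M$. By \eqref{eq:decay}, the function $W\mapsto f_\eps(\cdot,W)$ lies in $L^1(\fa_Q;\cK)$, and its derivatives satisfy the same bounds. By definition,
\[
I_\eps(m,W)=\int_{\bar U}e^{-\lambda_\eps(H_Q(\bar u))}\tau(k_Q(\bar u))f_\eps\big(m_Q(\bar u)m,W+H_Q(\bar u)\big)\,d\bar u.
\]
We take Fourier transforms in $W$, with kernel $e^{i\nu(W)}$. Fubini's theorem applies by \eqref{eq:decay} and \eqref{eq:GK}, and we obtain
\[
\widehat{I_\eps}(\nu)=A\big(\mathrm{reg},(s-\eps)\rho_Q+i\nu\big)\widehat{f_\eps}(\nu).
\]
The representation $\mathrm{reg}$ is a direct integral of irreducible tempered representations. By \eqref{eq:regular}, for large $n$,
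\[
B_\eps(\nu)=A\big(\mathrm{reg},(s-\eps)\rho_Q+i\nu\big)^{-1}(1+\Omega^2)^{-n}(1+|\nu|^2)^{-n}
\]
is a bounded operator on $\cK$. By Cauchy's estimates, we may also assume that its derivatives of order at most $r+1$ are integrable in norm, uniformly in $\eps$. Hence $B_\eps$ is the Fourier transform of a function $b_\eps\colon\fa_Q\to\mathcal B(\cK)$ with $\int\|b_\eps\|\leq C$.

Let $\Lambda$ be the non-negative Laplacian of $\fa_Q$. The function $(1+\Omega^2)^n(1+\Lambda)^nf_\eps$ is of the same form as $f_\eps$, with $\varphi$ replaced by a right derivative whose order and coefficients are bounded in $\eps$. Let $I_\eps'$ be the corresponding version of $I_\eps$. Then $f_\eps=b_\eps*I_\eps'$. Viewing both sides as $\cK$-valued functions, we get from the Cauchy-Schwarz inequality and \eqref{eq:step1} that
\[
\|f_\eps\|_\cv\leq C\|I_\eps'\|_\cv\leq C\Big(\int_M\|I_\eps'(m,\cdot)\|_\cv^2\,dm\Big)^{1/2}\lesssim\eps^{-t}.
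\]
The same holds for right derivatives of $f_\eps$ along $M$. Formula \eqref{eq:parametrix} on $M$ expresses the coordinates of $f_\eps(m,W)$ through inner products of such derivatives with vectors of bounded norm in $L^2(M;V)$. This proves \eqref{eq:step2}.

\medskip
\emph{Step 3. We insert the cutoff $\eta$.}
Let $Z=Y+W$, with $Y\in\fa_M$ and $W\in\fa_Q$. Then
\[
\eta(Z)=\prod_{\alpha\in\Theta}\eta_0(\alpha(Y))\sum_{S\subset\Delta\setminus\Theta}\ \prod_{\alpha\in S}\big(\eta_0(\alpha(Z))-1\big).
\]
We only need to consider $Y$ with $\alpha(Y)\geq-1$ for all $\alpha\in\Theta$. For these, $e^{-\lambda_\eps(Y)}\leq C$. Let $S\neq\emptyset$ and $\beta=\sum_{\alpha\in S}\alpha$. Proposition \ref{prp:cosets}, with $x=e$ and the weight $\lambda-a\beta$, and (E3) give
\[
\|e^{-a\beta(Y+\cdot)}f_\eps(e^Y,\cdot)\|_\cv\lesssim\eps^{-t_1}.
\]
Since $(\eta_0(u)-1)e^{au}$ is a Schwartz function, (E1) bounds the term indexed by $S$. The term with $S=\emptyset$ is covered by \eqref{eq:step2}. Thus
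\[
\|\eta(Y+\cdot)f_\eps(e^Y,\cdot)\|_\cv\lesssim\eps^{-t}.
\]
Finally, let $\mu=\rho_p-(2+s)\rho_M\in\cD_\Theta$. Then
\[
\eta(Z)e^{\mu_\eps(Z)}\varphi(e^Z)=e^{-(1+\eps)\rho_M(Y)}\,\eta(Y+W)f_\eps(e^Y,W).
\]
Integrating over $Y$ with (E3), we obtain $\gamma(\mu)\leq t<\gamma_0$. This contradicts the choice of $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $E(G)$ consist of the values of $p$ excluded in Lemma \ref{lem:regular} and their conjugates. By that lemma and Lemma \ref{lem:reduction}, it suffices to verify \eqref{eq:criterion} for the coordinates of $\varphi\in\cC_\tau$ when $(p,\tau)$ is regular. We absorb $k$ into $\varphi$ and $k'$ into $\tau$.

Since $F$ has compact support, there is a Schwartz function $F_1$ such that $F(u)=\int F_1(y)e^{-(1+iy)u}\,dy$. By \eqref{eq:ell},
\[
d_{\eps,\bar n}(Z)=\int_\R F_1(y)\,e^{-iy\eps\rho(Z)}\,e^{(\rho_p-\eps\rho)(Z)}\varphi(\bar ne^Z)\,w_y(j(\bar ne^Z))\,dy,
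\]
where $w_y(v)=e^{-(1+iy)\eps\rho(v+H(\bar n))}-1$. For $v\in\fc$ and $|\math\relax\mathbf n|\leq2r$, we have
\[
|\partial^{\mathbf n}w_y(v)|\leq C\eps(1+|y|)^{2r}(1+|\bar n|)(1+|v|).
\]
By Proposition \ref{prp:zero}, we can apply Proposition \ref{prp:cosets} with $\lambda=\rho_p$ and $t=\frac12$. This gives
\[
\|d_{\eps,\bar n}\|_\cv\lesssim\eps^{1/2}e^{-(\rho_p-\eps\rho)(H(\bar n))}(1+|\bar n|)^{2r+1}.
\]
Now \eqref{eq:criterion} follows from \eqref{eq:GK}.
\end{proof}

\begin{rem}\label{rem:left}
For a connected linear semisimple Lie group $G$, Herz's problem remains undecided only for those $p\in E(G)$ with $\max(p,p')<r$. We do not claim that equality fails for these values. They are excluded because a rank one intertwining operator may then fail to be invertible on the relevant vertical line. The only part of the argument that uses this invertibility is Step 2 in the proof of Proposition \ref{prp:zero}.
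\end{rem}

\end{document}
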